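\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hM}{\widehat{\mathcal{M}}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\operatorname{ev}}

\title{Disk Counting in Arbitrary Toric Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

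\begin{abstract}
We determine the orbi-disk invariants of every compact toric K\"ahler orbifold, with arbitrary torus-equivariant interior insertions and with no Gorenstein or semi-Fano hypothesis. Their generating functions are the components of the inverse of the big equivariant mirror map. It follows that the orbi-disk potential always converges near the large volume limit.
\end{abstract}

\maketitle

\section{Introduction}

A toric orbifold $\X$ has two natural Landau--Ginzburg mirrors. The Hori--Vafa superpotential is read off from the fan, and the mirror map relates its coefficients to the parameters of quantum cohomology. The orbi-disk potential counts holomorphic orbi-disks bounded by a moment map fiber; it was defined by Fukaya--Oh--Ohta--Ono \cite{FOOO1,FOOO2} for manifolds and by Cho--Poddar \cite{CP} for orbifolds. An open mirror theorem says that the mirror map identifies the two.

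Chan--Lau--Leung--Tseng \cite{CLLT} proved such a theorem for compact semi-Fano toric manifolds; see \cite{GI,WX} for other approaches to that case. Chan--Cho--Lau--Tseng conjectured the orbifold version in \cite{CCLT14} and treated toric Calabi--Yau orbifolds in \cite{CCLT16}. Chan--Cho--Lau--Leung--Tseng \cite[Theorem~1.1]{CCLLT} then proved it for compact toric orbifolds which are both Gorenstein and semi-Fano, with insertions of age at most one. These hypotheses exclude disk bubbling, and the proofs depend on this.

The closed theory needs no such hypotheses. Iritani \cite{Ir} and Coates--Corti--Iritani--Tseng \cite{CCIT20} constructed a mirror map for the big equivariant quantum cohomology of any semi-projective toric manifold or stack. Their superpotential has a term $y_kZ_k$ for each point $k$ of the fan lattice $N$. Iritani asked in \cite[Section~1]{Ir} whether the inverse mirror map $y_k(Q,\tau)$ is a generating function of open Gromov--Witten invariants. We show that it is.

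\begin{thm}[open mirror theorem]\label{thm:main}
Let $\X$ be any compact toric K\"ahler orbifold. Its orbi-disk potential, with bulk parameter $\tau$ in the full equivariant Chen--Ruan cohomology, is the extended Hori--Vafa superpotential evaluated at the inverse mirror map:
\[
W(\tau)=\sum_{k\in N}y_k(Q,\tau)\,Z_k .
\]
\end{thm}

The potential $W$ is defined in \eqref{eq:W}. Its coefficients include the invariants of \cite{CP,FOOO1,FOOO2}, by Proposition~\ref{prop:compare}. The theorem involves no coordinate change on the mirror torus, so it computes each invariant separately, through the combinatorial recursion of Lemma~\ref{lem:B}. For semi-Fano orbifolds, Gorenstein or not, it reduces to the explicit formula of Theorem~\ref{thm:formula}. It also extends to semi-projective toric orbifolds (Proposition~\ref{prop:semiproj}).

\begin{cor}\label{cor:conv}
For every compact toric K\"ahler orbifold, the orbi-disk potential, restricted to any finite-dimensional space of bulk parameters, converges near the large volume limit.
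\end{cor}

This extends \cite[Corollary~1.2]{CCLLT}. It needs a separate argument, because $W$ may now contain infinitely many of the monomials $Z_k$.

\begin{cor}\label{cor:KS}
The Kodaira--Spencer map $\alpha\mapsto\partial_\alpha W$ is an isomorphism from the big equivariant quantum cohomology ring of $\X$ to the completed monoid ring of disk classes. It induces an isomorphism from the big orbifold quantum cohomology ring to the Jacobian ring of $W$, formed in this monoid ring.
\end{cor}

The non-equivariant statement is due to \cite{FOOO3} for manifolds (see also \cite{Sm}), and was conjectured for orbifolds in \cite[Conjecture~2]{CCLT14}.

The proof of Theorem~\ref{thm:main} has three steps. First we collapse the boundary of the disk moduli spaces to virtual codimension two, so that equivariant classes can be integrated over them. This builds on the dimension argument for torus-invariant perturbations in \cite{FOOO1}. Next we show that $\partial_\alpha W\cdot\partial_{\alpha'}W=\partial_{\alpha\star\alpha'}W$ holds exactly. The degeneration we use is the one by which \cite[Section~2.6]{FOOO3} proves the non-equivariant identity modulo the Jacobian ideal. Woodward's quantum Kirwan map \cite{Wo}, which counts affine gauged maps, has an analogous property; Gonz\'alez \cite{Go} relates it to the toric mirror map. Finally we prove that this identity and the divisor equation determine $W$ from its leading terms.

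Like \cite{CCLLT}, we work within the Kuranishi theory of \cite{CP}. The foundational facts that we take as given are listed in Section~\ref{sec:CP}.

\section{Preparation}

\subsection{Toric orbifolds}
We follow \cite{BCS} and \cite[Section~2]{CCIT20}.

\subsubsection{Construction}
Let $(\Sigma,b_1,\dots,b_m)$ be a stacky fan in a lattice $N$ of rank $n$, and let $\X$ be the associated toric orbifold. We assume that its coarse moduli space is projective. Let $D_1,\dots,D_m$ be the toric divisors, $T=N\otimes S^1$ the compact torus, $\omega$ a toric K\"ahler form, and $L$ a Lagrangian fiber of the moment map.

Each $k\in N$ is uniquely a sum $\sum_i\Psi_i(k)b_i$ in which $\Psi_i(k)=0$ unless $b_i$ lies in the smallest cone containing $k$. This defines $\Psi(k)\in\Q^m_{\ge0}$. We put $|\beta|=\sum_i\beta_i$ for $\beta\in\Q^m$, and $|k|=|\Psi(k)|$.

\subsubsection{Twisted sectors}
The components $\X_\nu$ of the inertia orbifold are indexed by
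\[
{\rm Box}=\{\nu\in N\mid \Psi_i(\nu)<1\text{ for all }i\},
\]
and $\X_\nu$ has age $|\nu|$. Let $H=H^*_{{\rm CR},T}(\X;\C)$. Let $\one_\nu\in H$ be the fundamental class of $\X_\nu$, and $u_i\in H$ the equivariant class of $D_i$. Then $H$ has the basis
\[
\phi_k=\one_\nu\prod_iu_i^{\lfloor\Psi_i(k)\rfloor},\qquad k\in N,\quad \nu=\sum_i\{\Psi_i(k)\}b_i,
\]
where $\{\cdot\}$ is the fractional part. The Chen--Ruan product is
\begin{equation}\label{eq:CR}
\phi_k\phi_l=\begin{cases}\phi_{k+l}&\text{if $k$ and $l$ lie in a common cone},\\0&\text{otherwise}.\end{cases}
\end{equation}
Fix a basis $\chi_1,\dots,\chi_n$ of $\operatorname{Hom}(N,\Z)$. Then $H$ is free of finite rank over $H_T^*({\rm pt})=\C[\chi]$, and $\chi_j=\sum_i\langle\chi_j,b_i\rangle u_i$ in $H$.

\subsubsection{Disk classes and the Mori cone}
We identify $H_2(\X,L;\Q)$ with $\Q^m$ by $\beta_i=D_i\cdot\beta$. Then $\partial\beta=\sum_i\beta_ib_i$ and $H_2(\X;\Q)=\ker\partial$. The Chern--Weil Maslov index of $\beta$ is $2|\beta|$.

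Let $\OO\subset\Q^m$ be the group generated by all $\Psi(k)$. Put $\Lambda=\OO\cap\ker\partial$, and let $\Lambda_+$ be its intersection with the Mori cone. The set
\[
\OO_+=\bigsqcup_{k\in N}\big(\Psi(k)+\Lambda_+\big)
\]
is a finitely generated monoid, and its non-zero elements have positive area $\omega(\beta)$. The class $d(k,l)=\Psi(k)+\Psi(l)-\Psi(k+l)$ lies in $\Lambda_+$, and vanishes exactly when $k$ and $l$ lie in a common cone.

Write $Z^\beta$ for the monomials of $\C[\OO_+]$. Put $Q^d=Z^d$ for $d\in\Lambda_+$ and $Z_k=Z^{\Psi(k)}$, so that
\[
Z_kZ_l=Q^{d(k,l)}Z_{k+l}.
\]
Define derivations $\delta_i$ by $\delta_iZ^\beta=\beta_iZ^\beta$. A splitting of $\partial\colon\OO\to N$ writes $Z^\beta$ as a monomial in $Q$ times $x^{\partial\beta}$, where $x$ is the coordinate on the mirror torus. Then $x_j\partial/\partial x_j=\sum_i\langle\chi_j,b_i\rangle\delta_i$.

For a vector space $V$ and variables $t=(t_k)_{k\in N}$, let $V[[Q,t]]$ be the space of all formal sums of monomials $Q^dt^\ell$, $d\in\Lambda_+$, with coefficients in $V$. The sign $\equiv$ means that two series have the same constant term. Put $\A=\bigoplus_k\C Z_k$. Then $\A[[Q,t]]$ is a ring, the \emph{completed monoid ring}. By \eqref{eq:CR}, its quotient at $Q=t=0$ is identified with the ring $H$ by $Z_k\mapsto\phi_k$. The \emph{extended Hori--Vafa superpotential} is
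\[
F(t)=\sum_{k\in N}y_kZ_k:=W_0+\mathbf t,\qquad W_0=\sum_{i=1}^mZ_{b_i},\qquad \mathbf t=\sum_{k\in N}t_kZ_k .
\]

\subsection{The mirror map according to \cite{CCIT20,Ir}}
Let $(\,,)$ be the equivariant orbifold Poincar\'e pairing. Using genus $0$ equivariant Gromov--Witten invariants, define $g_d(\alpha_1,\dots,\alpha_l)\in H$ by
\[
\big(g_d(\alpha_1,\dots,\alpha_l),\gamma\big)=\langle\alpha_1,\dots,\alpha_l,\gamma\rangle_{0,l+1,d}.
\]
The quantum product at $\tau=\sum_k\tau_k\phi_k$ is $\alpha\star\alpha'=\sum_{d,l}\frac{Q^d}{l!}g_d(\alpha,\alpha',\tau^{\otimes l})$. The fundamental solution $M(\tau,z)={\rm id}+O(z^{-1})$ of the quantum connection satisfies $M\equiv{\rm id}$ and
\begin{equation}\label{eq:M}
z\partial_\alpha M=M\circ(\alpha\star),\qquad \partial_{u_i}M=(\delta_i+u_i/z)M,\qquad M1=1+\tau/z+O(z^{-2}).
\end{equation}

Let $\lambda\in\OO$. If the $b_i$ with $\lambda_i\notin\Z$ span a cone of $\Sigma$, put $\nu(\lambda)=\sum_i\{-\lambda_i\}b_i$ and
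\[
h(\lambda)=\prod_{i=1}^m\frac{\prod_{c\le0,\ c-\lambda_i\in\Z}(u_i+cz)}{\prod_{c\le\lambda_i,\ c-\lambda_i\in\Z}(u_i+cz)}\,\one_{\nu(\lambda)},
\]
expanded at $z=\infty$. Otherwise put $h(\lambda)=0$. Define a map $\I$, linear over $Q$, $t$ and $z^{\pm1}$, and a series $I$ by
\[
\I(Z^\beta)=\sum_{d\in\Lambda}Q^dh(d-\beta),\qquad I=\I\big(e^{\mathbf t/z}\big).
\]
Only $d\in\Lambda_+$ contribute, because $h(\lambda)=0$ unless the $b_i$ with $\lambda_i\notin\Z_{\ge0}$ span a cone. The identity $(u_i+\lambda_iz)h(\lambda)=h(\lambda-\Psi(b_i))$ gives
\begin{equation}\label{eq:shift}
\I\big((Z_{b_i}+z\delta_i)f\big)=(u_i+z\delta_i)\,\I(f).
\end{equation}
It also shows that $I$ is the Taylor expansion at $y_{b_i}=1$ of the usual extended $I$-function
\begin{equation}\label{eq:I}
I=e^{\sum_iu_i\log y_{b_i}/z}\sum_{d,\ell}Q^d\prod_iy_{b_i}^{\lambda_i}\prod_k\frac{y_k^{\ell_k}}{\ell_k!\,z^{\ell_k}}\;h(\lambda),\qquad \lambda=d-\sum_k\ell_k\Psi(k).
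\end{equation}
Here $k$ runs over $N\setminus\{b_1,\dots,b_m\}$ and $\ell_k\in\Z_{\ge0}$.

\begin{thm}[{\cite[Theorem~31]{CCIT15}, \cite[Theorems~4.28 and~7.2]{CCIT20}}]\label{thm:closed}
\leavevmode
\begin{enumerate}
\item There are $\tau(t)\in H[[Q,t]]$ and $\Upsilon\in H[z][[Q,t]]$ with $\tau(t)\equiv0$ and $I=M(\tau(t),z)\Upsilon$.
\item If all but finitely many $t_k$ are set to zero, the coefficients of $\tau(t)$ in a homogeneous $\C[\chi]$-basis of $H$ are convergent series in $(Q,t,\chi)$.
\end{enumerate}
\end{thm}

The references state (1) for finitely many $t_k$. The pair $(\tau,\Upsilon)$ is unique, by \eqref{eq:M} and induction on the order, so (1) holds for all variables at once. We call $\tau(t)$ the \emph{mirror map}.

Consider the following conditions on a series $U\in\A[[Q,\tau]]$:
\begin{align}
&\partial_\alpha U\cdot\partial_{\alpha'}U=\partial_{\alpha\star\alpha'}U\quad\text{for all }\alpha,\alpha'\in H,\label{eq:W1}\\
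&\partial_{u_i}U=\delta_iU\quad\text{for }i=1,\dots,m,\label{eq:W2}\\
&U\equiv W_0\quad\text{and}\quad\partial_{\phi_k}U\equiv Z_k\quad\text{for all }k\in N.\label{eq:W3}
\end{align}
The next lemma is essentially contained in \cite{CCIT20,Ir}. We include the short proof.

\begin{lem}\label{lem:B}
\leavevmode
\begin{enumerate}
\item There is a unique $P\in\A[z][[Q,t]]$ with $\I(Pe^{\mathbf t/z})=1+O(z^{-1})$, and it satisfies
\begin{equation}\label{eq:rec}
\I\big(Pe^{\mathbf t/z}\big)=1+\tau(t)/z+O(z^{-2}).
\end{equation}
\item The mirror map has an inverse $t(\tau)$, and $F(t(\tau))$ satisfies \eqref{eq:W1}--\eqref{eq:W3}.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\partial_k=\partial/\partial t_k$ and $\nabla_k=z\partial_k+(\partial_k\tau)\star$. By \eqref{eq:M},
\begin{equation}\label{eq:nabla}
\I\big(Z_ke^{\mathbf t/z}\big)=z\partial_kI=M\nabla_k\Upsilon .
\end{equation}
The constant term of the left side is $h(-\Psi(k))$. This is $\phi_k$ plus a $z\C[z]$-combination of classes $\phi_l$ with $|l|<|k|$. Such elements form a $\C[z]$-basis of $H[z]$, so $P=\sum_kP_kZ_k$ is determined order by order. By \eqref{eq:nabla}, the left side of \eqref{eq:rec} is $M\sum_kP_k\nabla_k\Upsilon$. The sum is polynomial in $z$ and is $1+O(z^{-1})$, so it equals $1$. This proves (1).

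The constant term of \eqref{eq:nabla} at $z=0$ gives $\partial_k\tau\equiv\phi_k$. Hence the mirror map can be inverted order by order, and \eqref{eq:W3} holds. Let $\kappa(\alpha)=\partial_\alpha F(t(\tau))$, so that $\kappa(\partial_k\tau)=Z_k$. Differentiating \eqref{eq:nabla} gives $\nabla_k\nabla_l\Upsilon=Q^{d(k,l)}\nabla_{k+l}\Upsilon$. Set $z=0$ and cancel the unit $\Upsilon|_{z=0}$. We get $\partial_k\tau\star\partial_l\tau=Q^{d(k,l)}\partial_{k+l}\tau$, which is \eqref{eq:W1}.

Let $v_i=\sum_k\Psi_i(k)y_k\partial_k-\delta_i$. By \eqref{eq:shift} and \eqref{eq:M},
\[
0=(zv_i-u_i)I=M\big((v_i\tau-u_i)\star\Upsilon+zv_i\Upsilon\big).
\]
So $v_i\tau=u_i$. By the chain rule $\kappa(\delta_i\tau)=-\sum_k(\delta_it_k)Z_k$, where $t_k=t_k(\tau)$. Therefore $\kappa(u_i)=\sum_k(\Psi_i(k)y_k+\delta_it_k)Z_k$, which is \eqref{eq:W2}.
\end{proof}

\subsection{Genus 0 open orbifold invariants according to \cite{CP}}\label{sec:CP}

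\subsubsection{Moduli spaces}
Let $\M(\beta,\boldsymbol\nu)$ be the moduli space of stable holomorphic orbi-disks in $(\X,L)$ of class $\beta$, with one boundary marked point $z_0$ and $l$ interior marked points of types $\boldsymbol\nu=(\nu_1,\dots,\nu_l)\in{\rm Box}^l$. The class of each disk component is a sum of the basic classes $\Psi(b_i)$ and $\Psi(\nu)$ \cite[Theorem~6.2]{CP}, so $\M(\beta,\boldsymbol\nu)$ is empty unless $\beta\in\OO_+$. Since $T$ acts freely on $L$, it acts freely on $\M(\beta,\boldsymbol\nu)$, and
\begin{equation}\label{eq:dim}
\operatorname{vdim}_\R\M(\beta,\boldsymbol\nu)/T=2\Big(|\beta|-1+\sum_j(1-|\nu_j|)\Big).
\end{equation}
The $j$-th interior evaluation map takes values in the rigidification $\overline\X_{\nu_j}$ of $\X_{\nu_j}$. We use the following standard features of the construction of Kuranishi structures.

\begin{enumerate}
\item[(K1)] The chart $V_p$ at a stable map $p$ consists of the nearby maps $w$ with $\bar\partial w\in E_p(w)$. The \emph{obstruction space} $E_p(w)$ is a finite-dimensional space of $(0,1)$-forms, supported away from the nodes, which surjects onto the cokernel of the linearized operator. Coordinate changes come from inclusions $E_q(w)\subset E_p(w)$ for $q$ near $p$. The maps of a fixed combinatorial type form a smooth stratum of $V_p$, and the gluing parameters are normal coordinates to it. Two choices of obstruction spaces can both be enlarged to their formal direct sum. See \cite{FO,CR,FOOOc}.

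\item[(K2)] For disks, the obstruction spaces are chosen $T$-equivariantly. They are compatible with splitting a disk at a boundary node, and with forgetting boundary marked points other than $z_0$. Transversal multisections are chosen with the same three properties. See \cite{CP,FOOO1,FOOO2}.

\item[(K3)] For closed genus $0$ curves, the obstruction spaces can also be chosen $T$-equivariantly \cite[Chapter~4]{FOOO3}, \cite{Fu}. We make the customary identification of the resulting closed invariants with the algebraic ones of \cite{AGV}. It is also made in \cite{CCLT16}, and hence in \cite{CCLLT}. See \cite{Si,Hi} for the comparison in the case of manifolds.
\end{enumerate}

The moduli spaces are oriented by the $T$-invariant trivialization of $TL$, as follows. Identify the disk with the upper half plane $\HH$, with $z_0=\infty$. Pinching a circle parallel to the boundary identifies the index of the linearized operator, on sections vanishing at $z_0$, with the index of a complex linear operator on a sphere. This gives it an orientation compatible with gluing. Interior marked points are oriented by $\HH$. So is the group $\operatorname{Aut}(\HH,\infty)$, which acts simply transitively on $\HH$.

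\subsubsection{Orbi-disk invariants}\label{sec:CPinv}
In \cite{CP}, each interior marked point is constrained to a twisted sector or to a toric divisor. For manifolds, \cite{FOOO2} allows any intersection of toric divisors. When the constrained space has virtual dimension $n$, the invariant is the weighted number of $T$-orbits in the zero set of a multisection as in (K2). The invariant is $1$ for the class $\Psi(b_i)$ with no interior point, and for the class $\Psi(\nu)$ with one interior point of type $\nu$ \cite{CP}. This includes the constant disk, for which $\nu=0$.

\section{Geometric constructions}

\subsection{Collapsing the boundary}
Cut a stable orbi-disk at its boundary nodes, and discard the constant disks that have no interior special point. We call the remaining parts its \emph{pieces}. Thus a piece is one disk component together with the spheres attached to it. A piece retains its interior marked points and a single boundary point, its \emph{root}, which is the special boundary point nearest to $z_0$.

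\begin{defn}
Write $w\sim w'$ if $w$ and $w'$ have the same pieces, up to reordering and up to translating each piece by its own element of $T$. The \emph{collapsed moduli space} is $\hM(\beta,\boldsymbol\nu)=\M(\beta,\boldsymbol\nu)/{\sim}$.
\end{defn}

Away from the boundary, $\hM$ is $\M/T$. On the boundary it also forgets how the pieces are attached to one another.

Call a choice of obstruction spaces \emph{piecewise} if $E(w)$ is a direct sum of spaces supported on the pieces of $w$, each depending $T$-equivariantly on its own piece alone. The choice in (K2) is piecewise, and so is the sum of two piecewise choices.

The charts of $\hM$ will be singular. By a \emph{stratified Kuranishi space} we mean a compact metrizable space with an oriented Kuranishi structure, with smoothness weakened as follows. The charts are uniformized by locally compact separable metrizable spaces, stratified by finitely many smooth manifolds. The top stratum is open, and the others have codimension at least two. All bundles and maps are continuous, and smooth on each stratum. A coordinate change identifies the smaller chart locally with the locus where the Kuranishi map lies in a subbundle $E_q\subset E_p$, and this condition is transversal on each stratum.

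\begin{lem}\label{lem:collapse}
A piecewise choice of obstruction spaces makes $\hM(\beta,\boldsymbol\nu)$ a stratified Kuranishi space of dimension \eqref{eq:dim}. The strata with $r$ pieces and $s$ interior nodes have codimension $2(r-1)+2s$. For each interior marked point there is a principal $T$-bundle $\mathcal P_j\to\hM$, defined on all charts, with an equivariant evaluation map $\mathcal P_j\to\overline\X_{\nu_j}$. The same construction applies to the space of disks with a prescribed interior node.
\end{lem}

\begin{proof}
Suppose that $w_a\sim w_a'$, $w_a\to w$ and $w_a'\to w'$. After passing to a subsequence, each piece of $w_a$ converges with its root to a stable orbi-disk, and the translations converge too. Forgetting boundary points other than the root contracts only discarded disks. So the pieces of these limits are exactly the pieces of $w$ and, up to translation, those of $w'$. Thus $\sim$ is closed, and $\hM$ is compact and metrizable.

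Fix an equivalence class $[p]$. If $q\in[p]$ is near $p$, then $E_q\subset E_p$ is an equality, since the ranks agree. Hence the charts centered on the compact set $[p]$ patch to a single orbifold with corners $V$ around $[p]$. Because $E$ is piecewise, reassembling the pieces of a solution of $\bar\partial w\in E(w)$ gives another solution. The preceding argument shows that $\sim$ is closed on $V$, and that all reassemblies of $w$ approach $[p]$ when $w$ does. So $[p]$ has compact saturated neighborhoods in $V$, and their quotients are compact and metrizable. We take the interiors of these quotients as charts. The local group is the automorphism group of the unordered collection of pieces of $p$. The obstruction bundles, Kuranishi maps and coordinate changes descend, because $E$ is piecewise.

A stratum with $r$ pieces is locally a product of $r$ smooth orbifolds, one for each piece modulo $T$. Adding \eqref{eq:dim} over the pieces gives its codimension.

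To obtain $\mathcal P_j$, repeat the construction without allowing the piece that carries the $j$-th point to be translated. Translation of that piece is then a free $T$-action with quotient $\hM$, and evaluation at the $j$-th point is well defined. None of these arguments is affected by prescribing an interior node.
\end{proof}

\begin{lem}\label{lem:vfc}
A stratified Kuranishi space $K$ of dimension $e$ has a virtual integral $\int_K\colon\check H^e(K;\Q)\to\Q$. For $e=0$, $\int_K1$ is the weighted number of zeros of any small multisection perturbation that is transversal on every stratum. Moreover:
\begin{enumerate}
\item Enlarging the obstruction spaces does not change $\int_K$.
\item Adding a complex vector bundle to the obstruction bundles, and any section of it to the Kuranishi maps, multiplies the integrand by its Euler class.
\item The integral is multiplicative for products. For a fiber product over a compact oriented orbifold, in which one of the two maps is a submersion on strata, it equals the integral over the product with the class of the diagonal inserted.
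\end{enumerate}
\end{lem}

\begin{proof}
This is the construction of \cite[Section~6]{FO}. We go through it to show that smoothness across strata is not needed. Choose a good coordinate system. Its construction, and the proof that small perturbations have compact Hausdorff zero sets, use only point-set topology; see \cite{FOOOs,FOOObook}.

Perturb the charts in order of increasing rank of the obstruction bundle. A perturbation on a smaller chart $V_q$ extends to a neighborhood in $V_p$ with values in $E_q$: extend it continuously, and then smooth it on one stratum at a time. In that neighborhood the zeros stay in $V_q$ and remain transversal. Over the remaining compact part of $V_p$, add a finite sum $\sum_a\rho_a\xi_a$, symmetrized under the local groups. Here the $\rho_a$ are cut-off functions that are smooth on strata, and the $\xi_a$ are small constant vectors in local trivializations. By Sard's theorem, generic $\xi_a$ give transversality on all strata.

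The zero set $\cZ$ is compact. Its part $\cZ^\circ$ in the top stratum is locally a finite weighted union of oriented $e$-manifolds. The rest is covered by countably many manifolds of dimension at most $e-2$. Hence $\check H^e(\cZ)=\check H^e_c(\cZ^\circ)$. A class on $K$ extends to a neighborhood, which contains $\cZ$ if the perturbation is small, and we integrate it over $\cZ^\circ$. On $K\times[0,1]$ the same construction gives a cobordism whose singular part has dimension at most $e-1$. So the integral does not depend on the choices.

For (1), extend a perturbation to the larger charts as above; the zero set does not change. For (2), first perturb the original Kuranishi map, and then make the added section transversal on the strata of $\cZ$. For (3), use a product perturbation, chosen by Sard's theorem so that the two maps are transversal on each pair of strata of the zero sets.
\end{proof}

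\subsection{The orbi-disk potential}
By Lemma~\ref{lem:collapse}, a class $\alpha_j\in H_T^*(\X_{\nu_j})$ pulls back to a class $\ev_j^*\alpha_j\in\check H^*_T(\mathcal P_j)=\check H^*(\hM)$.

\begin{defn}
Using the obstruction spaces of (K2), put
\[
n_\beta(\alpha_1,\dots,\alpha_l)=\int_{\hM(\beta,\boldsymbol\nu)}\prod_{j=1}^l\ev_j^*\alpha_j,
\]
and extend multilinearly to $H$. In the unstable case $\beta=0$, $l=0$, the value is $0$. The \emph{orbi-disk potential} is
\begin{equation}\label{eq:W}
W(\tau)=\sum_{\beta\in\OO_+}\sum_{l\ge0}\frac1{l!}\,n_\beta(\tau^{\otimes l})\,Z^\beta .
\end{equation}
\end{defn}

By Lemma~\ref{lem:vfc}(1), every piecewise choice gives the same numbers. By \eqref{eq:dim}, $n_\beta(\phi_{k_1},\dots,\phi_{k_l})$ vanishes unless
\begin{equation}\label{eq:deg}
|\beta|-1=\sum_j(|k_j|-1).
\end{equation}
So each monomial in $Q$ and $\tau$ occurs with only finitely many $Z_k$, and $W\in\A[[Q,\tau]]$.

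Choose $c>0$ such that every $cD_i$ is Cartier on the coarse space. Then $\phi_k$ is a rational multiple of the equivariant Euler class of $\bigoplus_i\mathcal O(cD_i)^{\oplus\lfloor\Psi_i(k)\rfloor}$ on its sector. By Lemma~\ref{lem:vfc}(2), we may therefore impose insertions $\phi_k$ by adding bundles to the obstruction bundle. We call this \emph{cutting down}.

\begin{prop}\label{prop:compare}
The invariants of Section~\ref{sec:CPinv} are the numbers $n_\beta(\alpha_1,\dots,\alpha_l)$, where $\alpha_j$ is the equivariant class of the $j$-th constraint.
\end{prop}

\begin{proof}
The constraint $D_i$ is the zero locus of the invariant section of $\mathcal O(D_i)$. By Lemma~\ref{lem:vfc}(1) and (2), $n_\beta$ is therefore the virtual count of the collapsed constrained space. A multisection as in (K2) is $T$-invariant, and on the boundary it is the direct sum of the multisections of the pieces. So it descends to this space.

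If there are $r\ge2$ pieces, their virtual dimensions modulo $T$ add up to $-2(r-1)$. One of them is negative, so the multisection has no zeros there. Elsewhere the charts are ordinary orbifolds and the zeros are transversal. A further small perturbation makes the multisection transversal on every stratum, and does not change the weighted number of zeros.
\end{proof}

\subsection{Two relations}

\begin{prop}\label{prop:div}
$W$ satisfies \eqref{eq:W2}.
\end{prop}

\begin{proof}
We must show that $n_\beta(u_i,\phi_{k_1},\dots,\phi_{k_l})=\beta_i\,n_\beta(\phi_{k_1},\dots,\phi_{k_l})$. Both sides vanish unless \eqref{eq:deg} holds, which excludes the unstable case. Cut down the space with $l$ interior points and perturb it. The zero set consists of finitely many weighted disks $w$ without nodes.

On the space with one more untwisted point, use the obstruction spaces and the perturbation pulled back by the map that forgets this point. These obstruction spaces are piecewise, and the perturbation is transversal on all strata. When the new point reaches the boundary of the domain it forms a constant piece, and all such configurations are equivalent. So the zero set over $w$ is the domain of $w$ with its boundary collapsed to a point. The invariant section of $\mathcal O(D_i)$ does not vanish at that point, since $L\cap D_i=\varnothing$. Its zeros have total multiplicity $D_i\cdot[w]=\beta_i$, and this is the integral of $u_i$.
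\end{proof}

\begin{prop}\label{prop:wdvv}
$W$ satisfies \eqref{eq:W1}.
\end{prop}

\begin{proof}
Let $\alpha,\alpha',\alpha_1,\dots,\alpha_l$ be among the $\phi_k$. We must show that
\begin{equation}\label{eq:wdvv}
\sum_{\beta'+\beta''=\beta}\ \sum_{J,J'}n_{\beta'}(\alpha,\alpha_J)\,n_{\beta''}(\alpha',\alpha_{J'})
=\sum_{\beta'+d=\beta}\ \sum_{J,J'}n_{\beta'}\big(g_d(\alpha,\alpha',\alpha_{J'}),\alpha_J\big),
\end{equation}
where $J\sqcup J'=\{1,\dots,l\}$. Take the collapsed space of class $\beta$ with interior points $p,p',z_1,\dots,z_l$, and cut it down by the given classes. We may assume that the result has dimension $2$, since otherwise both sides vanish. Perturb it transversally. The zero set $\cZ$ is a $2$-cycle which meets the lower strata in finitely many points, all in strata of codimension two.

For a smooth domain $\HH$ with $z_0=\infty$, put
\[
\zeta=\frac{p-p'}{p-\overline{p'}}\in\mathbb D=\{|\zeta|<1\}.
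\]
This extends continuously to the collapsed charts, with values in the sphere $\mathbb D\cup\{\infty\}$. Indeed, if $p$ and $p'$ lie on the same piece, then $\zeta$ is computed from that piece and its root, after contracting the spheres. If they lie on different pieces, then $\zeta=\infty$. We have $\zeta=0$ exactly when $p$ and $p'$ lie on the same tree of spheres.

We compute the degree of $\zeta|_\cZ$ over $\infty$ and over $0$. Both fibers are finite. We shall see that near each of their points the chart has the form $S\times\mathbb D$, where $S\times\{0\}$ is both the stratum and the fiber of $\zeta$. The local degree is then the weighted sign of the transversal zero in $S$, times the local degree of $\zeta$ on the normal disk. To check this, deform each branch $\mathfrak s(x,\eta)$ of the perturbed Kuranishi map to $\mathfrak s(x,0)$. This creates no new zeros in the fiber of $\zeta$.

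\smallskip
\emph{The fiber over $\infty$.} Here there are two pieces, containing $p$ and $p'$ respectively, and $S=S'\times S''$. Either piece can be attached to the other, at any boundary point except the root. This gives two open arcs of configurations. They are joined at the two configurations in which both pieces are attached to a constant disk carrying $z_0$. So the preimage of $S$ in the uncollapsed chart modulo $T$ is $S\times S^1$, and a collar of it collapses to $S\times\mathbb D$.

When the piece of $p$ is attached to that of $p'$ at $a\in\R$, the limit of $\zeta$ in the closed unit disk is $(a-p')/(a-\overline{p'})$. This runs once around the unit circle. On the other arc the limit is $1$. So the local degree on the normal disk is $\pm1$. To find the sign, normalize $p'=\sqrt{-1}$. Near the first arc, gluing identifies the chart with an open subset of $S'\times S''\times\{p\in\HH\}$, and preserves the orientations of Section~\ref{sec:CP}. Since $\zeta$ is holomorphic in $p$, the sign is $+1$.

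For given $(\beta',J)$, taking the union of pieces maps the product of the two smaller collapsed spaces into our space. Since the obstruction spaces are piecewise, our perturbation pulls back to a transversal perturbation of this product. Its zeros are the points just considered. By Lemma~\ref{lem:vfc}(3), the degree of $\zeta|_\cZ$ is the left side of \eqref{eq:wdvv}.

\smallskip
\emph{The fiber over $0$.} Here there is one interior node. It cuts off a sphere of some class $d$ carrying $p$, $p'$ and the points in $J'$. Let $\nu$ be the type of the node on the disk side, and let $r$ be its order. The normal coordinate is the gluing parameter $\eta$ of the orbifold node. The gluing parameter of the coarse curve is $\eta^r$, and $\zeta$ is $\eta^r$ times a nowhere vanishing function. So the local degree on the normal disk is $r$.

Let $\Delta$ be the closed locus of disks having such a node. Our perturbation restricts to a transversal perturbation of $\Delta$. So these points contribute $r$ times the integral of the insertions over $\Delta$. By the description of orbifold nodes in \cite[Section~5]{AGV},
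\[
\Delta=\big(\mathcal P\times_{\overline\X_\nu}Y\big)/T .
\]
Here $\mathcal P\to\hM'$ is the $T$-bundle associated with the node, over the collapsed space of class $\beta'$. The space $Y$ is the moduli space of closed genus $0$ stable maps of class $d$, and its evaluation map at the node is composed with the inversion of sectors.

Give $\Delta$ a second system of obstruction spaces, namely the direct sum of those of $\hM'$ and $T$-equivariant ones for $Y$. Choose the latter so large that evaluation at the node is a submersion on strata. Both systems are piecewise, so by Lemma~\ref{lem:vfc}(1) they give the same integral.

For $a\gg0$, choose an equivariant map from the charts of $\mathcal P$ to the free $T$-manifold $\mathbb E=(S^{2a+1})^n$, smooth on strata. It identifies $\Delta$ with the fiber product of $\hM'$ and $\mathbb E\times_TY$ over the compact orbifold $\mathbb E\times_T\overline\X_\nu$. By Lemma~\ref{lem:vfc}(3), the integral over $\Delta$ is $n_{\beta'}(\gamma,\alpha_J)$, where $\gamma$ is the equivariant virtual push-forward of the insertions from $Y$ to $\overline\X_\nu$. Integration over $\overline\X_\nu$ is $r$ times integration over $\X_\nu$. Hence $r\gamma$ is the component of $g_d(\alpha,\alpha',\alpha_{J'})$ on $\X_\nu$. Summing over $d$, $J'$ and $\nu$, we find that the degree of $\zeta|_\cZ$ is the right side of \eqref{eq:wdvv}.
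\end{proof}

\begin{lem}\label{lem:init}
$W$ satisfies \eqref{eq:W3}.
\end{lem}

\begin{proof}
Only the classes $\Psi(k)$ contribute at $Q=0$. Every sphere component of a stable orbi-disk in such a class is constant. If there is at most one interior marked point, stability then excludes spheres altogether.

With no interior point, $\Psi(k)$ is integral and $|k|=1$ by \eqref{eq:deg}, so $k$ is one of the $b_i$. With the single insertion $\one_\nu$, we have $\Psi(k)-\Psi(\nu)\in\Z^m_{\ge0}$ and $|k|=|\nu|$, so $k=\nu$. By Section~\ref{sec:CPinv}, $W\equiv W_0$ and $\partial_{\one_\nu}W\equiv Z_\nu$. Proposition~\ref{prop:div} gives $\partial_{u_i}W\equiv Z_{b_i}$. The classes $\one_\nu$ and $u_i$ generate $H$, so Proposition~\ref{prop:wdvv} gives $\partial_{\phi_k}W\equiv Z_k$ for all $k$.
\end{proof}

\section{The open mirror theorem}

\subsection{Uniqueness}
For an $n$-dimensional cone $\sigma\in\Sigma$, let $\mathfrak p_\sigma\subset H$ be the span of the $\phi_l$ with $l\notin\sigma$. By \eqref{eq:CR} this is a prime ideal with quotient $\C[\sigma\cap N]$, and $\bigcap_\sigma\mathfrak p_\sigma=0$.

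\begin{lem}\label{lem:der}
Every $\C$-linear derivation $\theta$ of $H$ preserves each $\mathfrak p_\sigma$. If $\theta u_i=0$ for all $i$, then $\theta=0$.
\end{lem}

\begin{proof}
Let $l\notin\sigma$, and let $k$ lie in the interior of $\sigma$. Then $\phi_k\phi_l=0$, so $\phi_k\,\theta\phi_l=-\phi_l\,\theta\phi_k\in\mathfrak p_\sigma$. Hence $\theta\phi_l\in\mathfrak p_\sigma$. In the domain $H/\mathfrak p_\sigma$, each $\phi_k$ with $k\in\sigma$ has a power that is a monomial in the $u_i$. So if $\theta$ kills all $u_i$, it induces zero on every $H/\mathfrak p_\sigma$.
\end{proof}

\begin{prop}\label{prop:unique}
At most one element of $\A[[Q,\tau]]$ satisfies \eqref{eq:W1}--\eqref{eq:W3}.
\end{prop}

\begin{proof}
Suppose that there are two. Choose $d$ of minimal area such that the coefficient $R\in\A[[\tau]]$ of $Q^d$ in their difference is non-zero. Identify $\A$ with $H$, so that $\delta_i\phi_k=\Psi_i(k)\phi_k$. Write $R=\sum_{a\ge0}R_a$, with $R_a$ homogeneous of degree $a$ in $\tau$. By \eqref{eq:W2},
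\begin{equation}\label{eq:R}
\partial_{u_i}R_{a+1}=(d_i+\delta_i)R_a .
\end{equation}
Now let $a\ge1$, and suppose that $R_j=0$ for $0<j<a$. Subtract the two equations \eqref{eq:W1}, and take the part of the $Q^d$-coefficient of degree $a-1$ in $\tau$. By \eqref{eq:W3} we obtain
\begin{equation}\label{eq:Leibniz}
(\partial_\alpha R_a)\,\alpha'+\alpha\,(\partial_{\alpha'}R_a)=\partial_{\alpha\alpha'}R_a .
\end{equation}
In particular, $\alpha\mapsto\partial_\alpha R_1$ is a derivation of $H$.

We claim that $R_0=0$. Suppose that $\phi_k$ occurs in $R_0$, and choose an $n$-dimensional cone $\sigma$ containing $k$. If $b_i\notin\sigma$, then $u_i\in\mathfrak p_\sigma$. Lemma~\ref{lem:der} and \eqref{eq:R} then give $(d_i+\delta_i)R_0\in\mathfrak p_\sigma$. Since $\Psi_i(k)=0$, the coefficient of $\phi_k$ shows that $d_i=0$. The relation $\sum_id_ib_i=0$ thus involves only the generators of $\sigma$, so $d=0$. But for $d=0$ we have $R_0=0$ by \eqref{eq:W3}. This proves the claim.

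Let $a\ge1$ be minimal with $R_a\ne0$. By \eqref{eq:Leibniz}, each $\tau$-coefficient of $\alpha\mapsto\partial_\alpha R_a$ is a derivation of $H$. By \eqref{eq:R}, it kills every $u_i$. Lemma~\ref{lem:der} shows that all derivatives of $R_a$ vanish, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The potential $W(\tau)$ satisfies \eqref{eq:W1}--\eqref{eq:W3} by Propositions~\ref{prop:div} and~\ref{prop:wdvv} and Lemma~\ref{lem:init}. So does $F(t(\tau))$, by Lemma~\ref{lem:B}. They are equal by Proposition~\ref{prop:unique}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:KS}]
By \eqref{eq:W1} and \eqref{eq:W3}, $\alpha\mapsto\partial_\alpha W$ is a ring isomorphism $(H[[Q,\tau]],\star)\to\A[[Q,\tau]]$. By \eqref{eq:W2}, it sends $\chi_j$ to $x_j\partial W/\partial x_j$. Now divide by the ideals that these elements generate.
\end{proof}

For manifolds, $\partial\tau/\partial t_k$ is the Seidel element of $k$ \cite{Ir}. The Kodaira--Spencer map therefore sends this Seidel element to $Z_k$, as conjectured in \cite{CLLT} for $k=b_i$.

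If $\X$ is only semi-projective, replace $N$ by $N\cap|\Sigma|$ as the index set, and define the mirror map by \eqref{eq:rec}.

\begin{prop}\label{prop:semiproj}
Theorem~\ref{thm:main} holds for semi-projective toric orbifolds.
\end{prop}

\begin{proof}
Let $\X$ be non-compact. Choose $b_\infty\in N$ with $-b_\infty$ in the interior of $|\Sigma|$, and cut the moment polyhedron by $\langle\cdot,b_\infty\rangle\ge-c$ for $c\gg0$. This gives a compact toric orbifold $\X'=\X\sqcup D_\infty$. The divisor $D_\infty$ is nef, since $c$ can be arbitrarily large.

If $D_\infty\cdot\beta=0$, then every component of a stable orbi-disk of class $\beta$ has intersection number zero with $D_\infty$. By connectedness, the whole disk lies in $\X$. So setting $Z^\beta=0$ whenever $D_\infty\cdot\beta>0$ turns $W^{\X'}(\tau)$ into $W^{\X}(\tau|_\X)$, and $F^{\X'}$ into $F^\X$. Moreover $h(\lambda)|_\X=0$ if $\lambda_\infty<0$. So the same substitution, followed by restriction to $\X$, turns \eqref{eq:rec} for $\X'$ into \eqref{eq:rec} for $\X$. The claim now follows from Theorem~\ref{thm:main} for $\X'$.
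\end{proof}

\subsection{Convergence}
From now on $\X$ is compact again. We prove Corollary~\ref{cor:conv} in the following form.

\begin{prop}
For every finite set $S\subset N$ there is $C>0$ such that
\[
|n_\beta(\phi_{k_1},\dots,\phi_{k_l})|\le l!\,C^{\,\omega(\beta)+l}\qquad\text{for all }\beta\text{ and all }k_1,\dots,k_l\in S .
\]
\end{prop}

\begin{proof}
Enlarge $S$ so that it contains the $b_i$ and a set $B$ for which $\{\phi_a\}_{a\in B}$ is a $\C[\chi]$-basis of $H$. Set $t_k=0$ for $k\notin S$, and put
\[
\tau_s=(1-s)\,\tau(t)+s\sum_{k\in S}t_k\phi_k,\qquad U(s)=W(\tau_s).
\]
By Theorem~\ref{thm:main}, $U(0)=F(t)$ is a polynomial. We must show that $U(1)$ converges.

The coefficients of $\tau_s$ in the basis $\{\phi_a\}$ converge, by Theorem~\ref{thm:closed}(2). At $Q=t=0$ we have $\partial_s\tau_s=0$ and $\partial\tau_s/\partial t_a=\phi_a$. Hence
\[
\partial_s\tau_s=\sum_{a\in B}f_a(s,Q,t,\chi)\,\frac{\partial\tau_s}{\partial t_a},
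\]
where each $f_a$ is holomorphic near $[0,1]\times\{0\}$ and vanishes for $Q=t=0$. Apply the ring homomorphism of Corollary~\ref{cor:KS} at $\tau_s$. It sends $\chi$ to $x\partial_xU$, so
\begin{equation}\label{eq:HJ}
\frac{\partial U}{\partial s}=\sum_{a\in B}f_a\big(s,Q,t,x\partial_xU\big)\,\frac{\partial U}{\partial t_a}.
\end{equation}
A formal solution whose coefficients are analytic in $s$ is determined by $U(0)$, because \eqref{eq:HJ} determines all its $s$-derivatives at $s=0$.

Choose finitely many non-zero generators $\gamma$ of $\OO_+$, including generators of $\Lambda_+$, and regard $w_\gamma=Z^\gamma$ as independent variables. Lift $F$ and the $f_a$ to these variables, using only generators of $\Lambda_+$ for the $f_a$. Lift $x_j\partial/\partial x_j$ to $\sum_\gamma\langle\chi_j,\partial\gamma\rangle w_\gamma\partial/\partial w_\gamma$. Then \eqref{eq:HJ} lifts to a Hamilton--Jacobi equation $\partial_sU=\mathcal H(s,q,\partial_qU)$ in $q=(w,t)$.

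The function $\mathcal H(s,q,p)$ is holomorphic near $\{s\in[0,1],\,q=0\}$, for all $p$, and vanishes at $q=0$. So the characteristic flow $\dot q=-\partial_p\mathcal H$, $\dot p=\partial_q\mathcal H$ preserves $\{q=0\}$. On this set the equation for $p$ is linear, so the characteristic through $(0,dF(0))$ exists for all $s\in[0,1]$. Along it $\partial_p^2\mathcal H=0$, so the first variation of $q$ satisfies a linear equation that does not involve the variation of $p$. The flow therefore carries the graph of $dF$ to a graph over a neighborhood of $q=0$, for every $s\in[0,1]$.

The method of characteristics now gives a solution that is holomorphic near $[0,1]\times\{0\}$. By uniqueness, its Taylor series becomes $U$ under $w_\gamma\mapsto Z^\gamma$. A monomial in $w$ that maps to $Z^\beta$ has degree at most a constant times $\omega(\beta)$. So absolute convergence at $s=1$ gives the estimate.
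\end{proof}

\subsection{Explicit formulas}
Suppose that $\X$ is semi-Fano, that is, $|d|\ge0$ for all $d\in\Lambda_+$. We do not assume that it is Gorenstein. Let $G=\{\nu\in{\rm Box}\mid0<|\nu|\le1\}$. For $d\in\Lambda_+$ and $\ell\in\Z_{\ge0}^G$, put $\lambda=d-\sum_\nu\ell_\nu\Psi(\nu)$. We consider only pairs with $h(\lambda)\neq0$, and set
\[
J(\lambda)=\{i\mid\lambda_i\in\Z_{<0}\},\qquad k(\lambda)=\nu(\lambda)+\sum_{i\in J(\lambda)}b_i,\qquad
o(d,\ell)=\sum_\nu\ell_\nu+\sum_i\lceil\lambda_i\rceil+\#J(\lambda).
\]
Let $c(a)=(-1)^{-a-1}(-a-1)!$ for $a\in\Z_{<0}$, and $c(a)=\Gamma(1-\{-a\})/\Gamma(1+a)$ otherwise. Define
\[
A_k(Q,y)=\sum_{k(\lambda)=k,\ o(d,\ell)=1}Q^d\prod_{i=1}^mc(\lambda_i)\,y_{b_i}^{\lambda_i}\prod_{\nu\in G}\frac{y_\nu^{\ell_\nu}}{\ell_\nu!}.
\]

\begin{thm}\label{thm:formula}
Let $\X$ be a compact semi-Fano toric K\"ahler orbifold, and let $\tau=\sum_{\nu\in G}\tau_\nu\one_\nu$. Then
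\[
W(\tau)=\sum_{i=1}^my_{b_i}Z_{b_i}+\sum_{\nu\in G}y_\nu Z_\nu,
\]
where the coefficients are determined by $y_{b_i}=\exp(-A_{b_i}(Q,y))$ and $\tau_\nu=A_\nu(Q,y)$.
\end{thm}

\begin{proof}
In \eqref{eq:I}, set $y_k=0$ for $k\notin G\cup\{b_1,\dots,b_m\}$. The leading term of $z^{-\sum\ell_\nu}h(\lambda)$ at $z=\infty$ is $\prod_ic(\lambda_i)\,z^{-o(d,\ell)}\phi_{k(\lambda)}$. The integer $o(d,\ell)$ satisfies
\[
o(d,\ell)=|d|+\sum_\nu\ell_\nu(1-|\nu|)+|k(\lambda)|\ \ge\ |k(\lambda)|.
\]
If $k(\lambda)\ne0$, then $o\ge1$, and equality forces $k(\lambda)\in G\cup\{b_1,\dots,b_m\}$. If $k(\lambda)=0$, then $(\lambda,\ell)$ is a relation among non-zero vectors, with non-negative integer coefficients of sum $o$. So either it is trivial or $o\ge2$. Hence $P=1$ in \eqref{eq:rec}, and
\[
\tau(t)=\sum_i(\log y_{b_i}+A_{b_i})\,u_i+\sum_{\nu\in G}A_\nu\one_\nu .
\]
This is an invertible change of the variables indexed by $G\cup\{b_1,\dots,b_m\}$. Now apply Theorem~\ref{thm:main}.
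\end{proof}

When $\X$ is Gorenstein, $G$ consists of the sectors of age one, and we recover the main theorem of \cite{CCLLT}. The next two examples lie outside its scope.

\begin{Example}
The teardrop $\mathbb P(1,3)$ has $b_1=3$ and $b_2=-1$. It is Fano but not Gorenstein, and $G=\{1,2\}$ consists of sectors of ages $1/3$ and $2/3$. Only $d=0$ contributes to the $A_k$. We find $y_{b_1}=y_{b_2}=1$, $\tau_2=y_2$ and $\tau_1=y_1-y_2^2/6$. Thus
\[
W=x^3+\tau_2x^2+\big(\tau_1+\tfrac16\tau_2^2\big)x+Qx^{-1}.
\]
In particular, $n_{\Psi(1)}(\one_2,\one_2)=1/3$.
\end{Example}

\begin{Example}
The Hirzebruch surface $\mathbb F_3$ is not semi-Fano. Take $b_1=(1,0)$, $b_2=(0,-1)$, $b_3=(-1,-3)$ and $b_4=(0,1)$, and write $Z_i$ for $Z_{b_i}$. Let $Q_1$ be the Novikov variable of the negative section $(1,-3,1,0)$, and $Q_2=Z_2Z_4$ that of the fiber. Modulo $Q_1^2$,
\[
\I(1)=1+Q_1\big(2u_2-z^{-1}u_2(2u_1+3u_2+2u_3)\big)+O(z^{-2}).
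\]
Modulo $Q_1$, and for $i=1,3$,
\begin{gather*}
\I(Z_2)=u_2+Q_2z^{-1}+O(z^{-2}),\\
\I(Z_2^2)=u_2^2-zu_2+O(z^{-1}),\qquad \I(Z_iZ_2)=u_iu_2+O(z^{-1}).
\end{gather*}
Solving \eqref{eq:rec} with $\tau=0$ gives $P=1+Q_1Z_2+O(Q_1^2)$ and
\[
W(0)=W_0+Q_1Z_2\,(2Z_1+3Z_2+2Z_3-Z_4)+O(Q_1^2).
\]
Auroux \cite{Au} obtained the potential $W_0+Q_1Z_2(Z_1+2Z_2)$ by deforming the complex structure, which is not a $T$-invariant perturbation. To first order in $Q_1$, the difference is
\[
Q_1Z_2\,(Z_1+Z_2+2Z_3-Z_4)=Q_1Z_2\Big(x_1\frac{\partial}{\partial x_1}-x_2\frac{\partial}{\partial x_2}\Big)W_0 .
\]
So to this order the two potentials differ by a change of the coordinates $x$, as one expects from a change of perturbation.
\end{Example}

\begin{thebibliography}{99}
\footnotesize

\bibitem{AGV} Abramovich D., Graber T., Vistoli A., Gromov--Witten theory of Deligne--Mumford stacks, \textit{Amer. J. Math.} \textbf{130} (2008), 1337--1398.

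\bibitem{Au} Auroux D., Special Lagrangian fibrations, wall-crossing, and mirror symmetry, \textit{Surv. Differ. Geom.} \textbf{13} (2009), 1--47.

\bibitem{BCS} Borisov L.A., Chen L., Smith G.G., The orbifold Chow ring of toric Deligne--Mumford stacks, \textit{J. Amer. Math. Soc.} \textbf{18} (2005), 193--215.

\bibitem{CCLLT} Chan K., Cho C.-H., Lau S.-C., Leung N.C., Tseng H.-H., A note on disk counting in toric orbifolds, \textit{SIGMA} \textbf{16} (2020), 055, arXiv:1902.05904.

\bibitem{CCLT14} Chan K., Cho C.-H., Lau S.-C., Tseng H.-H., Lagrangian Floer superpotentials and crepant resolutions for toric orbifolds, \textit{Comm. Math. Phys.} \textbf{328} (2014), 83--130, arXiv:1208.5282.

\bibitem{CCLT16} Chan K., Cho C.-H., Lau S.-C., Tseng H.-H., Gross fibrations, SYZ mirror symmetry, and open Gromov--Witten invariants for toric Calabi--Yau orbifolds, \textit{J. Differential Geom.} \textbf{103} (2016), 207--288.

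\bibitem{CLLT} Chan K., Lau S.-C., Leung N.C., Tseng H.-H., Open Gromov--Witten invariants, mirror maps, and Seidel representations for toric manifolds, \textit{Duke Math. J.} \textbf{166} (2017), 1405--1462, arXiv:1209.6119.

\bibitem{CR} Chen W., Ruan Y., Orbifold Gromov--Witten theory, \textit{Contemp. Math.} \textbf{310} (2002), 25--85.

\bibitem{CP} Cho C.-H., Poddar M., Holomorphic orbi-discs and Lagrangian Floer cohomology of symplectic toric orbifolds, \textit{J. Differential Geom.} \textbf{98} (2014), 21--116, arXiv:1206.3994.

\bibitem{CCIT15} Coates T., Corti A., Iritani H., Tseng H.-H., A mirror theorem for toric stacks, \textit{Compos. Math.} \textbf{151} (2015), 1878--1912, arXiv:1310.4163.

\bibitem{CCIT20} Coates T., Corti A., Iritani H., Tseng H.-H., Hodge-theoretic mirror symmetry for toric stacks, \textit{J. Differential Geom.} \textbf{114} (2020), 41--115, arXiv:1606.07254.

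\bibitem{Fu} Fukaya K., Lie groupoid, deformation of unstable curve, and construction of equivariant Kuranishi charts, arXiv:1701.02840.

\bibitem{FOOO1} Fukaya K., Oh Y.-G., Ohta H., Ono K., Lagrangian Floer theory on compact toric manifolds.~I, \textit{Duke Math. J.} \textbf{151} (2010), 23--174.

\bibitem{FOOO2} Fukaya K., Oh Y.-G., Ohta H., Ono K., Lagrangian Floer theory on compact toric manifolds~II: bulk deformations, \textit{Selecta Math. (N.S.)} \textbf{17} (2011), 609--711.

\bibitem{FOOO3} Fukaya K., Oh Y.-G., Ohta H., Ono K., Lagrangian Floer theory and mirror symmetry on compact toric manifolds, \textit{Ast\'erisque} \textbf{376} (2016), arXiv:1009.1648.

\bibitem{FOOOs} Fukaya K., Oh Y.-G., Ohta H., Ono K., Shrinking good coordinate systems associated to Kuranishi structures, \textit{J. Symplectic Geom.} \textbf{14} (2016), 1295--1310.

\bibitem{FOOOc} Fukaya K., Oh Y.-G., Ohta H., Ono K., Construction of Kuranishi structures on the moduli spaces of pseudo-holomorphic disks: I, II, arXiv:1710.01459, arXiv:1808.06106.

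\bibitem{FOOObook} Fukaya K., Oh Y.-G., Ohta H., Ono K., Kuranishi structures and virtual fundamental chains, \textit{Springer Monographs in Mathematics}, Springer, 2020.

\bibitem{FO} Fukaya K., Ono K., Arnold conjecture and Gromov--Witten invariant, \textit{Topology} \textbf{38} (1999), 933--1048.

\bibitem{Go} Gonz\'alez E., Quantum Kirwan and shift operators, arXiv:2612.20245.

\bibitem{GI} Gonz\'alez E., Iritani H., Seidel elements and potential functions of holomorphic disc counting, arXiv:1301.5454.

\bibitem{Hi} Hirschi A., Properties of Gromov--Witten invariants defined via global Kuranishi charts, arXiv:2312.03625.

\bibitem{Ir} Iritani H., A mirror construction for the big equivariant quantum cohomology of toric manifolds, \textit{Math. Ann.} \textbf{368} (2017), 279--316, arXiv:1503.02919.

\bibitem{Si} Siebert B., Algebraic and symplectic Gromov--Witten invariants coincide, arXiv:math/9804108.

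\bibitem{Sm} Smith J., Quantum cohomology and closed-string mirror symmetry for toric varieties, arXiv:1802.00424.

\bibitem{Wo} Woodward C., Quantum Kirwan morphism and Gromov--Witten invariants of quotients I, II, III, \textit{Transform. Groups} \textbf{20} (2015).

\bibitem{WX} Woodward C., Xu G., An open quantum Kirwan map, arXiv:1806.06717.

\end{thebibliography}

\end{document}
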